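\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\rad}{rad}
\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\E{\mathbb E}
\def\cF{\mathcal F}\def\cQ{\mathcal Q}\def\cC{\mathcal C}
\def\cD{\mathcal D}\def\cZ{\mathcal Z}\def\cP{\mathcal P}
\def\one{\mathbf 1}

\title{On monogenic cubic fields with nonzero central zeta value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Soundararajan showed that $\zeta_K(1/2)\ne0$ for a positive proportion of quadratic fields $K$. We prove the same, unconditionally, for the cubic fields defined by the polynomials $x^3+ax+b$ ordered by height. In particular, $\gg X^{5/6}$ monogenic cubic fields of absolute discriminant at most $X$ have negative central value. The main input is an exact summation formula for the mean square of the associated Dirichlet polynomials.
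\end{abstract}
\maketitle

\section{Central values of Dedekind zeta functions: a brief overview}

Let $K$ be a number field of degree $n$ whose Galois closure has group $S_n$, and write $\zeta_K(s)=\zeta(s)L(s,K)$. The Artin $L$-function $L(s,K)$ has root number $+1$, and its central value is expected to be positive. As $\zeta(1/2)<0$, this amounts to $\zeta_K(1/2)<0$.

\subsection{Quadratic fields}
For $n=2$, Soundararajan \cite{Sou} proved nonvanishing for at least $7/8$ of the discriminants $8d$ with $d>0$ odd and squarefree. His proof compares the first two mollified moments of $L(1/2,K)$.

\subsection{Cubic fields}
For $n=3$, Shankar, S\"odergren and Templier \cite{SST2} proved that $\zeta_K(1/2)$ is negative infinitely often, and nonzero for at least $X^{0.67}$ fields of absolute discriminant at most $X$. Under the Generalized Riemann Hypothesis, Ahlquist \cite{Ahl} has obtained nonvanishing for $75\%$ of cubic fields.

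Another standard family consists of the \emph{monogenized} fields, that is, fields given with a generator of their ring of integers, ordered by the height of its minimal polynomial. It has symplectic symmetry \cite[Theorem 1.1]{SST1}, but the support obtained there is too small to give nonvanishing.

\subsection{Main results}
The following is recorded as open in the introduction of \cite{SST1}.

\begin{question}
Does $\zeta_K(1/2)\neq0$ hold for a positive proportion of the members of a family of $S_n$-fields with $n\ge3$?
\end{question}

We answer it for monogenized cubic fields, with no unproved hypothesis.

\begin{teo}\label{main}
There is $c>0$ with the following property. For all large $X$, there are at least $cX^{5/6}$ pairs of integers $|a|\le X^{1/3}$, $|b|\le X^{1/2}$ such that $x^3+ax+b$ is irreducible, has squarefree discriminant, and defines a field $K$ with $\zeta_K(1/2)<0$.
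\end{teo}

An irreducible binary cubic form represents $1$ a bounded number of times (see \cite{Ben}). Applied to the index form, this shows that each field occurs boundedly often in Theorem \ref{main}. We deduce:

\begin{teo}
There are $\gg X^{5/6}$ monogenic non-Galois cubic fields $K$ of absolute discriminant at most $X$ with $\zeta_K(1/2)<0$.
\end{teo}

The constant $c$ is very small and we do not compute it. The main difficulty is that the family has only $X^{5/6}$ members, while its conductors have size $X$.

\subsection{Notation and conventions}
We write $e(x)=e^{2\pi ix}$, $A=X^{1/3}$ and $B=X^{1/2}$. The letters $c,C$ denote positive absolute constants which may change between occurrences, and $r$ denotes an arbitrarily large fixed exponent. A starred sum runs over invertible residues. On $(0,\infty)$ we use the operator $\cD=(2x\frac d{dx}+1)^2$. Note that $\int\cD u(x)x^{-1/2}dx=0$ for compactly supported $u$. Finally, $\|u\|$ is the largest of the suprema of $|(x\frac d{dx})^iu|$, for $i$ up to a sufficiently large absolute constant.

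\section{The family $x^3+ax+b$}

\subsection{Basics}
For $f\in\Z[x]$ put
\begin{equation}\label{rho}
\rho_f(n)=\frac1n\sideset{}{^*}\sum_{t\bmod n}\ \sum_{x\bmod n}e\Big(\frac{tf(x)}n\Big).
\end{equation}
This is real and multiplicative, since $\sum_{d\mid n}\rho_f(d)$ counts the roots of $f$ modulo $n$. When $f=x^3+ax+b$ we omit the subscript and set $\Delta=-4a^3-27b^2$ and
\[
Z_p(s)=1+\rho(p)p^{-s}-\one_{p\mid\Delta}\,p^{-2s}.
\]
The factor $Z_p$ depends only on $(a,b)$ modulo $p$. With $x=p^{-s}$, it is one of $1-x$, $1$, $1+2x$, $1-x^2$, $1+x-x^2$. Hence $Z_p(1/2)>0$, and $|Z_p(s)|\gg1$ on $\Re s=1/2$.

Let $\cF$ be the set of $(a,b)$ with $\Delta$ squarefree and $a\equiv1\pmod 3$. On $\cF$, Hensel's lemma gives $Z(s):=\sum\rho(n)n^{-s}=\prod_pZ_p(s)$.

\begin{lem}\label{euler}
On $\cF$, the Dirichlet series of $1/Z_p$ has a majorant independent of $(a,b)$ whose value at $s=0.45$ is $O(1)$. If moreover $f$ defines a field $K$, then
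\[
L(s,K)=Z(s)\zeta_K(2s)H(s),
\]
where $H$ is holomorphic and $O(1)$ on $\Re s\ge0.45$, and $H(1/2)\gg1$.
\end{lem}
\begin{proof}
We have $Z_2\in\{1,1-x\}$ and $Z_3=1$. For $p\ge5$ a majorant is $(1-2x)^{-1}$, and $5^{0.45}>2$. For each splitting type, both $L_p(s,K)/Z_p(s)$ and the Euler factor of $\zeta_K(2s)$ equal $1+(1+\rho(p))x^2+O(|x|^3)$.
\end{proof}

\subsection{Known results}\label{known}
We use three standard inputs.

(K1) Among monic cubics with coefficients $|a_i|\le H^i$, the proportion whose discriminant is divisible by $m^2$ for some squarefree $m>M$ is $\ll_\epsilon H^\epsilon(M^{-1/2}+H^{-1/5})$ \cite[Theorem 4.4]{BSW}. Translating $x$ gives the same for our family.

(K2) For non-Galois cubic $K$, $L(s,K)$ is attached to a dihedral cusp form. So by the density theorem of Kowalski and Michel \cite{KM} there is $\delta_0>0$ such that $L(s,K)\ne0$ for $\Re s\ge1-\delta_0$, $|\Im s|\le(\log X)^3$, for all but $O(X^{1/10})$ such fields of absolute discriminant at most $X^2$. For the nonexceptional fields, the usual approximation by the Euler product over $p\le(\log X)^C$ gives
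\[
|\log L(s,K)|\ll\log\log\log X\qquad\Big(\Re s\ge1-\frac2{\log\log X},\ |\Im s|\le(\log X)^2\Big).
\]

(K3) If $h\ge0$ is multiplicative, $h(p)\ll1$ and $\sum_p\sum_{\nu\ge2}h(p^\nu)p^{-\nu}\log p^\nu\ll1$, then \cite[Theorem 01]{HT}
\[
\sum_{n\le x}h(n)\ll\frac x{\log 2x}\exp\Big(\sum_{p\le x}\frac{h(p)}p\Big).
\]

\subsection{A larger family}\label{larger}
We shall also sum over all integer polynomials
\[
f(x)=gx^3+3c_1x^2+a_1x+b_1,\qquad g\ge1,\quad0\le c_1<g.
\]
They satisfy $g^2f(x)=y^3+a_fy+b_f$, where $y=gx+c_1$, $a_f=ga_1-3c_1^2$ and $b_f=g^2b_1-ga_1c_1+2c_1^3$. The original family is the case $g=1$.

\section{Overview of the method and a mean square estimate}

\subsection{Averages}
Fix an even Schwartz function $w\ge0$ on $\R^2$ with $\widehat w(0)=1$ and $\widehat w$ supported in $(-1,1)^2$. Then
\[
\avg\Psi=\frac1{AB}\sum_{a,b\in\Z}w(a/A,b/B)\Psi(a,b)
\]
defines a probability measure, whose $L^p$ norms we denote by $\|\cdot\|_p$. We write $\E$ and $\|\cdot\|_p^*$ for the mean and norms under Haar measure on $\widehat\Z^2$. By Poisson summation, $\avg\Psi=\E\Psi$ whenever $\Psi$ is a sum of functions of period at most $A$. Our basic sums are
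\[
S(u;\nu)=\sum_{n\ge1}\frac{\rho(n)\nu(n)}{\sqrt n}\cD u(n),\qquad S(u)=S(u;1).
\]
The operator $\cD$ removes the poles at $s=1$ coming from reducible polynomials.

The proof has two parts. In this section we bound the mean square of $S(u)$ up to length $\sqrt X$. Poisson summation in $(a,b)$ followed by reciprocity, as in Young's work on elliptic curves \cite{You}, leads to the phase $h^3\,\overline{mn}/k^2$. The extra polynomials of \S\ref{larger}, which we may add by positivity, remove the coprimality conditions on $m$ and $n$. A second Poisson summation then becomes possible.

This estimate leaves no room for a long mollifier when $n$ is close to $\sqrt X$. In \S\ref{proof} we therefore mollify the terms $n\approx\sqrt X/Q$ only with primes up to a small power of $Q$. This suffices because these terms carry the small weight $\log Q/\log X$.

\subsection{A summation formula}
For finitely supported $u_1,u_2$ define, summing over the family of \S\ref{larger},
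\[
\cQ(u_1,u_2)=\frac1{AB}\sum_fw\Big(\frac{a_f}A,\frac{b_f}B\Big)\sum_{m_1,n_1\ge1}\frac{\rho_f(m_1)\rho_f(n_1)}{\sqrt{m_1n_1}}u_1(gm_1)u_2(gn_1).
\]
Keeping only $g=1$ gives
\begin{equation}\label{pos}
\|S(u;\nu)\|_2^2\le\cQ(\nu\cD u,\overline{\nu\cD u}).
\end{equation}
Put $\lambda(\mu,z)=(\mu^2z^3,\mu z^3,-3\mu z^2)$ and $w_1(x)=\int w(x,y)\,dy$.

\begin{prop}\label{formula}
We have $\cQ=\cQ_0+\cQ_1$, where
\begin{align*}
\cQ_0&=\frac1A\sum_aw_1(a/A)\sum_mu_1(m)u_2(m)\kappa_a(m),\\
\cQ_1&=\sum_{k\ne0}\ \sideset{}{^*}\sum_{\mu\bmod k}\ \sum_{z\bmod k}\ \sum_{\substack{m,n\ge1,\ h\in\Z\\ n\equiv\mu m,\ h\equiv zn\ (k)}}\frac{u_1(m)u_2(n)}{(mn)^{3/2}}\widehat w\Big(\frac{hA}{mn},\frac{kB}{mn}\Big)e\Big(\frac{h^3}{mnk^2}+\frac{\lambda(\mu,z)\cdot(m,n,h)}{k^2}\Big).
\end{align*}
Here $\kappa_a\ge0$ is multiplicative, $\kappa_a(p)=1/p+O(p^{-2}+\one_{p\mid a}/p)$, and $\kappa_a(p^\nu)\ll\nu p^{-2\nu/3}$.
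\end{prop}
\begin{proof}
Put $m=gm_1$ and $n=gn_1$. Opening \eqref{rho} gives phases $e(\beta_1f(x_1)-\beta_2f(x_2))$ with reduced fractions $\beta_1=t_1/m_1$ and $\beta_2=t_2/n_1$. Write $x_1=x_2+\delta$ with $0\le\delta<m_1$, and $y=gx_2+c_1\in[0,n)$.

Apply Poisson summation in the integer variables $a_1$ and $f(x_2)$. The frequency dual to $f(x_2)$ lets $t_2$ range over all integers coprime to $n_1$. Call the other frequency $l$, and set
\[
k=t_1n_1-t_2m_1,\qquad z=t_1\delta-lm_1,\qquad h=nz+ky.
\]
Then, modulo $1$,
\[
\beta_1f(x_1)-\beta_2f(x_2)-la_1\equiv\frac{ha_f+kb_f}{mn}+\phi,\qquad\phi=\frac{ky^3}{mn}+\frac{3y^2z}m+\frac{t_1(3y\delta^2+g\delta^3)}{m_1}.
\]
The change of variables to $(a_f,b_f)$ has Jacobian $g^3$. So each term equals
\[
u_1(m)u_2(n)(mn)^{-3/2}\widehat w(hA/mn,kB/mn)e(\phi).
\]

Suppose $k\ne0$. There are unique integers $s,s',\mu$ with $st_1-s'm_1=1$, $0\le\mu<|k|$ and
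\[
(t_2,n_1)=\mu(t_1,m_1)+k(s',s).
\]
Moreover $(t_2,n_1)=1$ if and only if $(\mu,k)=1$. Conversely, $(k,\mu,m,n)$ with $n\equiv\mu m\pmod k$ determines $gs=(n-\mu m)/k$. It therefore determines $g=(m,gs)$, then $t_1$ modulo $m_1$, and then $t_2$.

Next, $(\delta,l)\mapsto z$ is a bijection onto $\Z$. Also $(z,y)\mapsto(z\bmod k,h)$ is a bijection onto the pairs with $h\equiv zn\pmod k$. Since $\delta\equiv sz\pmod{m_1}$ and $n_1=\mu m_1+ks$,
\[
\phi-\frac{h^3}{mnk^2}\equiv3yz^2\Big(\frac s{m_1}-\frac{n_1}{m_1k}\Big)+gz^3\Big(\frac{s^2}{m_1}-\frac{n_1^2}{m_1k^2}\Big)=\frac{\lambda(\mu,z)\cdot(m,n,h)}{k^2}\pmod1.
\]
The last expression is unchanged modulo $1$ if $z$ or $\mu$ is shifted by $k$. This gives $\cQ_1$.

If $k=0$, then $\beta_1=\beta_2$. Undoing the summation in $a_1$ gives $\cQ_0$ with
\[
\kappa_a(m)=\sum_{gm_1=m}\frac1{g^2m_1}\sum_{\substack{c_1\bmod g\\ g\mid3c_1^2+a}}\ \sideset{}{^*}\sum_{t\bmod m_1}\Big|\frac1{m_1}\sum_{x\bmod m_1}e\Big(\frac{tf(x)}{m_1}\Big)\Big|^2 ,
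\]
where $a_f=a$. This is multiplicative by the Chinese Remainder Theorem. For $m=p$, note that $x_1^3+ax_1\equiv x_2^3+ax_2$ has at most $3p$ solutions, and $2p+O(1)$ if $p\nmid a$. For $m=p^\nu$, there are $O(g^{1/2})$ values of $c_1$, and the inner average is $\ll(g/m_1)^{1/3}$ by Hua's bound for cubic exponential sums.
\end{proof}

For the rest of this section, let $1/4\le M,N\le X$, let $U_1,U_2$ be smooth and supported in $[1,4]$ with $\|U_i\|\le1$, put $V_i=\cD U_i$, and take
\[
u_1(m)=\one_{d_1\mid m}V_1(m/M),\qquad u_2(n)=\one_{d_2\mid n}V_2(n/N).
\]
We set
\[
d=d_1d_2,\qquad P=MN,\qquad Y=P/X,\qquad\Omega=d(1+Y)(M/N+N/M).
\]
Detect the divisibility conditions by additive characters, indexed by $\theta=(\theta_1,\theta_2,0)$ with $\theta_i\in d_i^{-1}\Z/\Z$. Poisson summation in $(m,n,h)$, over a lattice of index $k^2$, gives
\begin{equation}\label{dual}
\cQ_1=\frac1d\sum_\theta\sum_{k\ne0}\ \sum_{\xi\in k^2\theta+\Z^3}\cC(k,\xi-k^2\theta)\,I(k,\xi).
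\end{equation}
Here, for $\xi=(m',n',j)$,
\[
I(k,\xi)=\frac1{k^2}\iiint\frac{V_1(m/M)V_2(n/N)}{(mn)^{3/2}}\widehat w\Big(\frac{hA}{mn},\frac{kB}{mn}\Big)e\Big(\frac{h^3/(mn)+\xi\cdot(m,n,h)}{k^2}\Big)dm\,dn\,dh.
\]
For $\xi\in\Z^3$, $\cC(k,\xi)$ counts the pairs $(\mu,z)$ modulo $k$, with $\mu$ invertible, such that
\begin{equation}\label{cong}
\xi\equiv\lambda(\mu,z)\pmod k,\qquad m'+\mu n'+\mu zj+\mu^2z^3\equiv0\pmod{k^2}.
\end{equation}
This count is multiplicative in $k$. Both factors in \eqref{dual} are governed by
\[
t=(j^3+27m'n')/k^2.
\]

\subsection{The dual weights}

\begin{lem}\label{arith}
Suppose $\xi\in\Z^3$ and $\cC(k,\xi)\ne0$, and put $q=(j,k)$, $q'=(n',k)$. Then $t\in\Z$, $q'\mid m'$, and
\begin{equation}\label{adm}
q\mid3q',\qquad q'^2\mid q^3.
\end{equation}
Let $p^\nu\,\|\,k$. If $p\nmid j$, then $\cC(p^\nu,\xi)=1$. Otherwise $\cC(p^\nu,\xi)\ll p^{v_p(q')+\lfloor v_p(q)/2\rfloor}$. This bound can be divided by $p$ if $p\ge5$ and either $p\nmid t$ or $v_p(n')\le\nu$.
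\end{lem}
\begin{proof}
For a solution of \eqref{cong} we have $q=(3z^2,k)$ and $q'=(z^3,k)$, which gives the divisibilities. There are integers $\alpha,\beta,\gamma$ with
\[
n'=\mu z^3+k\alpha,\quad j=-3\mu z^2+k\beta,\quad m'=\mu^2z^3-k\mu(\alpha+z\beta)+k^2\gamma.
\]
Expanding,
\[
t=27\mu z^3\gamma-9\mu(z^2\beta^2+3\alpha z\beta+3\alpha^2)+k(\beta^3+27\alpha\gamma).
\]

Now let $k=p^\nu$. If $p\nmid j$, then $z\equiv-3n'/j$ and $\mu\equiv m'/n'$ are determined. In general $\mu n'\equiv m'$ leaves $q'$ values $\mu=\mu_0+yk/q'$. For each of them, $3\mu z^2\equiv-j$ has $O(p^{\lfloor v_p(q)/2\rfloor})$ solutions.

If $p\ge5$ divides $j$, then $p\mid z$, and the formulas above give
\[
27\Big(\frac{\mu n'-m'}k\Big)^2+4\mu t\equiv0\pmod p.
\]
As a congruence in $y$, this has degree exactly $2$ when $v_p(n')\le\nu$. It has degree exactly $1$ when $v_p(n')>\nu$ and $p\nmid t$.
\end{proof}

\begin{lem}\label{arch}
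With $T$ running over the powers of $2$ in the range $k^2/P\ll T\ll Y$,
\[
I(k,\xi)\ll\sum_TT^{-2/3}P^{-5/6}\Big(1+\frac{|m'|}{TN}+\frac{|n'|}{TM}+\frac{|j|}{T^{2/3}P^{1/3}}+\frac{|t|}T\Big)^{-r}.
\]
If $j=0$, each term may be multiplied by $(k^2/TP)^r$.
\end{lem}
\begin{proof}
Split the $h$-integral smoothly into the range $|h|\ll(Pk^2)^{1/3}$ and dyadic ranges beyond it. Write the size of a range as $H=(TP^2)^{1/3}$. The support of $\widehat w$ forces $T\ll Y$. After rescaling, the piece is $T^{-2/3}P^{-5/6}\Phi$ times the integral of a weight with bounded derivatives against
\[
e\big(\Phi(\zeta^3/(xy)+\alpha x+\beta y+\gamma\zeta)\big),\qquad x,y\asymp1.
\]
Here $\Phi=TP/k^2$ and $(\alpha,\beta,\gamma)=(m'/TN,\,n'/TM,\,j/T^{2/3}P^{1/3})$, so that $\Phi(\gamma^3+27\alpha\beta)=t/T$.

In the first range $\Phi=1$, and integration by parts suffices. In the others $|\zeta|\asymp1$. Integration by parts then saves any power of $\Phi(1+|\alpha|+|\beta|+|\gamma|)$, unless $|\alpha|,|\beta|,|\gamma|\asymp1$.

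In that case replace $(y,\zeta)$ by $(xy,x\zeta)$, so that the phase becomes $\Phi x(\zeta^3/y+\alpha+\beta y+\gamma\zeta)$. The bracket has Hessian $3\zeta^4/y^4$ and at most one critical point, with critical value $\alpha+\gamma^3/(27\beta)$. Stationary phase in $(y,\zeta)$ gives $\Phi^{-1}e(\Phi x(\alpha+\gamma^3/27\beta))$ times a function of $x$ with bounded derivatives. Integration by parts in $x$ finishes the proof.
\end{proof}

\begin{lem}\label{count}
Let $G\ge\max(2,d)$, let $t_0$ be a nonzero integer, and let $q,q'\le G$ satisfy \eqref{adm}. Consider the solutions of $27xy=t_0k^2-d^2j^3$ with
\[
q\mid j,\quad q'\mid(k,x,y),\quad 0<|j|\le G^{2/3},\quad 0<|k|\le G,\quad|x|,|y|\le G.
\]
Their number is $\ll|t_0|^Cq^{1/10}(\log G)^{0.55}G^{5/3}/(qq')$.
\end{lem}
\begin{proof}
If $xy=0$, then $j$ determines $|k|$, and the bound is clear. If $xy\ne0$ and $q>G^{1/100}$, use the divisor bound.

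Otherwise divide $j$ by $q$, and $k,x,y$ by $q'$. The equation becomes $27xy=t_0k^2-Dj^3$ with $D=d^2q^3/q'^2$, and we may assume $|x|\le|y|$. Given $j$ and $y$, the integer $|k|$ lies in an interval of length $O(|y|)$. It therefore has $O(\varrho(|y|))$ values, where $\varrho(y)$ counts the roots of $t_0k^2\equiv Dj^3\pmod y$.

Put $\chi=(\frac{t_0Dj}\cdot)$. For $p\nmid2t_0Dj$ we have $\varrho(p^\nu)=1+\chi(p)$. For all $p$ we have $\varrho(p^\nu)\ll(t_0,p^\nu)p^{\lfloor\nu/2\rfloor}$. So the sum of $\varrho(y)/y$ over $y\mid(2t_0Dj)^\infty$ is $\ll|t_0|^C(\log\log 9G)^C$. Applying (K3) to the remaining factor of $y$ gives
\[
\sum_{y\le G/q'}\varrho(y)\ll|t_0|^C\frac G{q'}(\log G)^{0.55}\Big(1+\prod_{2<p\le\exp\sqrt{\log G}}\Big(1+\frac{\chi(p)}p\Big)\Big).
\]
Expand the product as $\sum\chi(l)/l$. The terms $l>G^{1/2}$ total $O(1)$ by Rankin's trick. For $1<l\le G^{1/2}$, the sum of $\chi(l)$ over $j$ is $O(l)$. Hence the product is $O(1)$ on average over $|j|\le G^{2/3}/q$.
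\end{proof}

\subsection{The off-diagonal terms}

\begin{prop}\label{off}
We have
\begin{equation}\label{off1}
\cQ_1\ll\Omega^C\big(Y^{1/6}(\log X)^C+X^{-1/26}\big).
\end{equation}
If $d=1$ and $M=N$, then also $\cQ_1\ll(1+Y)^C(\log X)^{0.55}$.
\end{prop}
\begin{proof}
Only $|k|\ll P/B$ contribute to \eqref{dual}, so we may assume $P\gg X^{1/2}$. Let $q,q'$ be attached to $\xi-k^2\theta$ as in Lemma \ref{arith}. The integers $x=dm'$ and $y=dn'$ are divisible by $q'$. Also $t_0=d^2t$ is an integer, congruent modulo $q'$ to $d^2$ times the value of $t$ at $\xi-k^2\theta$. Hence
\[
\cC(k,\xi-k^2\theta)\le\varpi(q,q'):=q'\prod_{p\mid q}Cp^{\lfloor v_p(q)/2\rfloor}\prod_{p\mid q,\ p\nmid6t_0}p^{-1}.
\]

\emph{Step 1: $j\ne0$, $t\ne0$.} Over the pairs \eqref{adm} we have $\sum\varpi(q,q')q^{1/10}/(qq')\ll|t_0|$. Indeed, the Euler factor is $1+O(p^{-9/5})$ for $p\nmid6t_0$, and $O(1)$ otherwise.

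Consider the terms in which the bracket in Lemma \ref{arch} has dyadic size $R$. They satisfy $1\le|t_0|\ll d^2RT$, and Lemma \ref{count} applies with $G=(CR\Omega)^3P^{1/2}$. The total contribution is
\[
\ll(\log X)^{0.55}\sum_{T\ll Y}\ \sum_{R\gg\max(1,1/d^2T)}T^{-2/3}R^{-r}(R\Omega)^C\ll\Omega^CY(\log X)^{0.55}.
\]

\emph{Step 2: $j\ne0$, $t=0$.} Given $j$, there are $O(\tau(d^2j^3))$ pairs $(m',n')$. For each, the weights with $|k|\le G$ sum to $\ll G\tau(j)^C\prod_pp^{\lfloor v_p(j)/2\rfloor}$. The mean value in $j$ of these divisor-type factors is at most a power of a logarithm. So each $T$ contributes
\begin{equation}\label{tzero}
\ll d^C(\log X)^CP^{-1/2}G,
\end{equation}
where $G\ll(TP)^{1/2}$ bounds $|k|$. The total is $\ll d^CY^{1/2}(\log X)^C$.

\emph{Step 3: $j=0$, $\xi\ne0$.} Now $q=|k|$, and $k\mid3z^2$ in \eqref{cong}.

If $m'n'\ne0$, then $k$ and $t_0\neq0$ leave $O(\tau(t_0))$ choices of $(x,y)$. Each has weight $\ll|t_0||k|^{3/2+\epsilon}/\rad(k)$. Since $\sum_{k\le G}1/\rad(k)\ll G^\epsilon$, these terms give
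\[
\ll\Omega^C\sum_TT^{-2/3}P^{-5/6}(TP)^{3/4+\epsilon}\ll\Omega^CP^{-1/13}.
\]

If one of $x,y$ vanishes, \eqref{cong} shows that the other is divisible by $(z^3,k^2)\gg|k|^{3/2}$. The bracket in Lemma \ref{arch} is then $\gg|k|^{1/2}(k^2/TP)^{1/2}/\Omega$. Using the last sentence of that lemma and $\cC\le k^2$, the sum over $k$ and $\xi$ is $\ll\Omega^C\sum_{T\gg1/P}T^{-2/3}P^{-5/6}\ll\Omega^CP^{-1/6}$.

\emph{Step 4: $\xi=0$.} The weight $\mathfrak c(k)=\sum_\theta\cC(k,-k^2\theta)$, summed over $\theta$ with $k^2\theta\in\Z^3$, is multiplicative. At $p^\nu$ it equals $\varphi(p^\nu)p^{\lfloor\nu/3\rfloor}$ if $p\nmid d$, and is at most $p^{2v_p(d)+4\nu/3}$ otherwise. Therefore $\mathfrak c(k)/k=(1*\eta)(k)$ with $\sum_{l\le x}|\eta(l)|\ll d^Cx^{2/3}$. It follows that
\[
\sum_{1\le k\le x}\mathfrak c(k)/k=\mathfrak c_0x+O(d^Cx^{2/3})\qquad(x>0).
\]
On the other hand,
\[
I(k,0)=\frac1{k^2}\iint\frac{V_1(m/M)V_2(n/N)}{\sqrt{mn}}\psi\Big(\frac k{mn}\Big)dm\,dn,\qquad\psi(y)=\int\widehat w(hA,yB)e(h^3/y^2)\,dh.
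\]
Rescaling $h$ by $|y|^{2/3}$ shows that $\psi(y)$ and $y\psi'(y)$ are $O(|y|^{2/3})$. By partial summation,
\[
\sum_{k\ne0}\frac{\mathfrak c(k)}{k^2}\psi\Big(\frac k{mn}\Big)=\mathfrak c_0\int\psi(y)\frac{dy}{|y|}+O\big(d^C(P/B)^{1/3}P^{-2/3}\big).
\]
The main term does not depend on $m$, so it integrates to zero against $V_1(m/M)m^{-1/2}$. The error contributes $O(d^CY^{1/6})$. This proves \eqref{off1}.

\emph{Step 5: cancellation in Step 2.} Let $d=1$ and $M=N$. By \eqref{off1} we may assume $(\log X)^{-C}\le Y\le\log X$. It remains to show that the terms with $t=0$ and $j\ne0$ total $O(1)$.

Split $\widehat w$ smoothly according to whether its second variable is $O((\log X)^{-C'})$ or not. Lemma \ref{arch} holds uniformly for both parts. By \eqref{tzero}, the first part contributes $O(1)$ if $C'$ is large.

Let $I'$ be the integral for the second part. Then $N^{5/3}I'$ is a smooth function of $(k/N,m'/N,n'/N,j/N^{2/3})$, whose Schwartz seminorms up to any fixed order are $(\log X)^{O(1)}$. Fix the signs of $k,m',n'$ and put $j=-3(m'n')^{1/3}$. The Mellin transform $\widetilde I(s_0,s_1,s_2)$ of $I'$ in $|k|,|m'|,|n'|$ is holomorphic for $\Re s_i>0$. It is bounded by $N^{\Re(s_0+s_1+s_2)-5/3}(\log X)^{O(1)}$, with rapid decay on vertical lines.

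Replacing $h$ by $mnh$ gives
\[
I'=\iint V_1(m/N)V_2(n/N)(mn)^{-5/2}F\Big(\frac k{mn},\frac{m'}{mn^2},\frac{n'}{m^2n}\Big)dm\,dn
\]
for a smooth function $F$. Since $V_i=\cD U_i$, integration by parts shows that $\widetilde I$ is
\begin{equation}\label{zeros}
(s_0+s_1+2s_2-2)^2(s_0+2s_1+s_2-2)^2
\end{equation}
times a function with the same properties.

Now consider the Dirichlet series $\sum\cC(k,\xi)|k|^{-s_0}|m'|^{-s_1}|n'|^{-s_2}$, where $m'n'$ is a cube. Scaling $\mu$ and $z$ by units shows that $\cC(p^\nu,\xi)$ depends only on $\nu$, $v_p(m')$ and $v_p(n')$. So the series is an Euler product. Let $p\ge5$, $\nu\ge1$ and $v=v_p(j)$.
\begin{itemize}
\item If $v=0$, then $\xi=\lambda(\mu,z)$ is soluble in $\Z_p^\times$, so $\cC(p^\nu,\xi)=1$.
\item If $v=1$, a solution of \eqref{cong} would force $\nu=1$ and $\{v_p(m'),v_p(n')\}=\{1,2\}$. This contradicts the congruence modulo $p^2$, so $\cC(p^\nu,\xi)=0$.
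\item If $v=2$, then $\cC(p^\nu,\xi)\ll p^{\min(\nu,3)}$. For $\nu=2$, the second congruence in \eqref{cong} leaves at most three values of $z$ for each $\mu$. For the other $\nu$ use Lemma \ref{arith}, noting that $v_p(n')=3$ if $\nu\ge3$.
\end{itemize}
For $v\ge3$ or $p\le3$ we use the general bound $\cC(p^\nu,\xi)\ll p^{\min(\nu,3v/2)+\lfloor v/2\rfloor}$. It follows that the series is
\[
\zeta(s_0)\zeta(3s_1)\zeta(3s_2)\zeta(s_1+2s_2)\zeta(2s_1+s_2)
\]
times a product converging absolutely for $\Re s_0\ge1-\delta$ and $\Re s_1,\Re s_2\ge\frac13-\delta$, for some $\delta>0$.

Apply Mellin inversion just to the right of $(1,\frac13,\frac13)$, and move $s_0$ to $\Re s_0=1-\delta$. In the residue at $s_0=1$, the factor \eqref{zeros} cancels the poles of the last two zeta factors and still vanishes at $s_1=s_2=\frac13$. Move $s_1$ to the left, and then $s_2$ in the residue at $s_1=\frac13$. The final residue is zero, and every remaining integral is $O(N^{-\delta/2})$.
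\end{proof}

By (K3), the diagonal $\cQ_0$ of one dyadic block is $O(1)$, because $\prod_{p\mid a,\,p\le4X}(1+C/p)$ is bounded on average over $a$. Together with \eqref{pos}, this gives the following.

\begin{cor}\label{block}
Let $S^\sharp(N)$ be the supremum of $|S(u)|$ over $u$ supported in $[N,3N]$ with $\|u\|\le1$. For every $N>0$,
\[
\|S^\sharp(N)\|_2\ll(1+N^2/X)^C(\log X)^{0.275}.
\]
\end{cor}
\begin{proof}
For fixed $u$ and $N\le X$ this is Proposition \ref{off}. For $N>X$ it follows from $|\rho(n)|\le n$. To take the supremum, expand $u(Nx)$ as a Fourier series times a fixed cutoff, at the cost of a few more derivatives in $\|u\|$.
\end{proof}

\section{Proof of the main result}\label{proof}

\subsection{Setup}
We use a mollifier built from blocks of primes, following Harper \cite{Har} and Radziwi\l\l--Soundararajan \cite{RS}. Its factors are capped, in the spirit of the barrier events of \cite{Har2}. The sieve weights are those of the Brun--Hooley sieve \cite{FH}. The separate treatment of the terms closest to $\sqrt X$ goes back to \cite{SY,Li}.

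Let $\ell_0$ be a large absolute constant. For $\ell\ge\ell_0$ put
\[
y_\ell=\exp(e^{-\ell^2}\log X),\qquad D_\ell=\lceil\exp(\ell^{3/2})\rceil,\qquad R_\ell=y_\ell^{2D_\ell},\qquad Q_\ell=y_\ell^{D_\ell^2}.
\]
We use only indices with $y_\ell\ge2$, so $\ell^2\le\log\log X+1$. Let $\cP_\ell$ be the set of primes in $(y_{\ell+1},y_\ell]$, and put
\[
v_\ell=\sum_{p\in\cP_\ell}\frac1p\le2\ell+O(1),\qquad\sigma_\ell(s)=\sum_{p\in\cP_\ell}\frac{\min(1,|s|\log p)}p,\qquad\cZ_\ell=\prod_{p\in\cP_\ell}Z_p.
\]
We have $\prod_{\ell\ge i}y_\ell^{D_\ell}\le R_i$. By taking $\ell_0$ large, we make $R_i$ an arbitrarily small power of $Q_i$, and $Q_i$ an arbitrarily small power of $X$. Let $i_1$ be the least index with $\log Q_{i_1}\le(\log X)^{1/100}$. Then $\log y_{i_1}=(\log X)^{1/100+o(1)}$.

A function of $(a,b)$ has \emph{degree $D$ on $\cP_\ell$} if it is a sum of products of at most $D$ functions, each periodic modulo a prime of $\cP_\ell$. If each $\Psi_\ell$ has degree $4D_\ell$ on $\cP_\ell$, then $|\prod\Psi_\ell|^4$ is a sum of functions of period at most $A$. Hence
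\begin{equation}\label{indep}
\Big\|\prod_\ell\Psi_\ell\Big\|_4=\prod_\ell\|\Psi_\ell\|_4^*.
\end{equation}
With $d$ running over products of at most $D_\ell$ distinct primes of $\cP_\ell$, and with $\mu$ now the M\"obius function, define
\[
\cZ_\ell^+=\sum_d\prod_{p\mid d}(Z_p-1),\quad\cZ_\ell^-=\sum_d\prod_{p\mid d}(Z_p^{-1}-1),\quad E_\ell=1-\cZ_\ell^-\cZ_\ell^+,\quad\nu_\ell(n)=\sum_d\mu(d)\one_{d\mid n}.
\]

\begin{lem}\label{moll}
There are functions $W_\ell\ge0$ of degree $2D_\ell$ on $\cP_\ell$ such that:
\begin{enumerate}
\item $\|W_\ell\|^*_4\le2\exp(v_\ell/2+\ell/5)$;
\item $\|W_\ell\cZ_\ell(\frac12)-1\|_4^*\ll e^{-c\ell}$;
\item $\|W_\ell\cZ_\ell(\frac12+s)\|_4^*\le e^{C\sigma_\ell(s)}+e^{-\ell}$ if $\Re s=0$ or $|s|\le1/\log y_{\ell_0}$;
\item $\|W_\ell\cZ^+_\ell(\frac12+s)\|_4^*+e^{v_\ell/2}\|W_\ell E_\ell(\frac12+s)\|_4^*\le e^{C\sigma_\ell(s)}+2e^{-\ell}$ if $\Re s=0$.
\end{enumerate}
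The constants do not depend on $\ell_0$.
\end{lem}
\begin{proof}
By \eqref{rho}, $\E\rho(p)=0$ and $\E\rho(p)^2=1-1/p$. So $U=\log\cZ_\ell(\frac12)+v_\ell/2$ is a sum of independent terms of size $O(p^{-1/2})$ and mean $O(p^{-3/2})$. By Hoeffding's inequality, $\|U\|_k^*\ll\sqrt{k\ell}$ for all $k\ge1$, and $U<-\ell/5$ has probability $O(e^{-c\ell})$.

Put $F(x)=\min(e^{-x/2},e^{\ell/10})$ and $W_\ell'=e^{v_\ell/2}F(U)^2$. Then
\[
W'_\ell\le e^{v_\ell/2+\ell/5},\qquad W_\ell'\cZ_\ell(\tfrac12)=\min(1,e^{U+\ell/5}).
\]
Moreover $\E|Z_p(\frac12+s)/Z_p(\frac12)|^4=1+O(\min(1,|s|\log p)/p)$. Hence $W'_\ell$ satisfies (1)--(3), without the factor $2$ and the term $e^{-\ell}$.

Write $D=D_\ell$. By Jackson's theorem there is a real polynomial $\Pi$ of degree $D$ with $|\Pi-F|\ll e^{\ell/10}D^{-1/4}$ on $[-D^{3/4},D^{3/4}]$. Outside this interval, Chebyshev's extremal inequality gives $|\Pi(x)|\le2e^{\ell/10}(2|x|/D^{3/4})^D$. The moments of $U$ give $\|(2U/D^{3/4})^D\|_{16}^*\le2^{-D}$. So $W_\ell=e^{v_\ell/2}\Pi(U)^2$ satisfies
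\[
\|W_\ell-W'_\ell\|_8^*\ll e^{C\ell}D^{-1/4}.
\]
Since $\|\cZ_\ell(\frac12+s)\|_8^*\le e^{C\ell}$, we obtain (1)--(3).

Finally, $\cZ_\ell^\pm$ is the Taylor polynomial of degree $D$ of $\zeta\mapsto\prod_{p\in\cP_\ell}(1+\zeta(Z_p^{\pm1}-1))$, evaluated at $\zeta=1$. On the critical line, this product has $\|\cdot\|_{16}^*\le e^{C\ell}$ for $|\zeta|\le2$. Cauchy's estimate gives $\|\cZ_\ell^\pm-\cZ_\ell^{\pm1}\|_{16}^*\ll2^{-D}e^{C\ell}$, and (4) follows.
\end{proof}

Put $W=\prod_\ell W_\ell$. By \eqref{indep} and Mertens' theorem,
\begin{equation}\label{Wsize}
\prod_{\ell<i}\|W_\ell\|_4^*\le e^{0.6i^2+O(i)},\qquad\|W\|_4\le(\log X)^{0.6+o(1)}.
\end{equation}

\subsection{Key estimates}
Fix $i$ with $\ell_0\le i\le i_1$. For a set $J$ of indices $\ell\ge i$, let $J'$ be its complement among those indices, and let $\nu_J=\prod_{\ell\in J'}\nu_\ell$.

\begin{lem}\label{sieve}
Let $C_1$ be an absolute constant. If $u$ is supported in an interval $[x_0,x_0R_i^{C_1}]\subset(0,\sqrt{X/Q_i}\,]$, then
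\[
\|S(u;\nu_J)\|_2^2\ll\|u\|^2D_i\prod_{\ell\in J}e^{v_\ell}.
\]
\end{lem}
\begin{proof}
Assume $\|u\|=1$ and apply \eqref{pos}. For $\cQ_1$, split $u$ dyadically and expand $\nu_J$ into at most $R_i$ divisibility conditions. Each term has $\Omega\ll R_i^C$ and $Y\ll1/Q_i$. So \eqref{off1} gives $\cQ_1\ll1$.

For $\cQ_0$, let $\omega_\ell(m)$ count the primes of $\cP_\ell$ dividing $m$. Then
\[
\nu_\ell(m)^2\le\one_{\omega_\ell(m)=0}+2^{-D_\ell}8^{\omega_\ell(m)}.
\]
Expand the product over $\ell\in J'$, apply (K3) to each multiplicative function that results, and average over $a$. Every dyadic range of $m\ge y_i$ contributes
\[
\ll\prod_{\ell\in J'}\big(e^{-v_\ell}+2^{-D_\ell}e^{7v_\ell}\big)\ll\frac1{\log y_i}\prod_{\ell\in J}e^{v_\ell},
\]
and there are $O(D_i\log y_i)$ such ranges. The terms $m<y_i$ are bounded by the Euler product over $p\le y_i$, which gives $O(\prod_{\ell\in J}e^{v_\ell})$.
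\end{proof}

\begin{lem}\label{window}
Let $u$ be supported in $[x_0,x_0y_i]\subset(0,\sqrt X/Q_i]$, with $(x\frac d{dx})^ku\ll_k(\log y_i)^{-k}$ for all $k\ge0$. Then
\[
\|\one_\cF WS(u)\|_{4/3}\ll D_i\,e^{0.6i^2+O(i)}.
\]
\end{lem}
\begin{proof}
On $\cF$ we have $Z\prod_{\ell\in J'}\cZ_\ell^-=\sum\rho(n)\nu_J(n)n^{-s}$. Multiply $Z$ by $1=\prod_{\ell\ge i}(\cZ_\ell^-\cZ_\ell^++E_\ell)$ and expand. This gives
\[
S(u)=\sum_J\sum_{l\ge1}\frac{b_J(l)}{\sqrt l}S(u(l\,\cdot);\nu_J),\qquad B_J(s):=\sum_lb_J(l)l^{-s}=\prod_{\ell\in J}E_\ell\prod_{\ell\in J'}\cZ_\ell^+.
\]
By Lemma \ref{euler}, $B_J$ has a majorant independent of $(a,b)$ whose value at $0.45$ is at most $R_i^C$. So for a suitable absolute $C_2$, the terms $l>R_i^{C_2}$ of this majorant total at most $1/R_i$ at $s=1/2$. By Lemma \ref{sieve} and \eqref{Wsize}, we may remove or restore these terms at a cost $(\log X)^C/R_i=o(1)$.

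Let $V$ be a smooth cutoff equal to $1$ on $[x_0R_i^{-C_2},x_0y_i]$, and supported within a factor $2$ of this interval. Write $u(x)=\int\check u(t)x^{-it}dt$, where $\check u(t)\ll\log y_i\,(1+|t|\log y_i)^{-r}$. For $l\le R_i^{C_2}$ we have $u(lx)=u(lx)V(x)$. Up to the error above, $S(u)$ therefore equals
\[
\int\check u(t)\sum_JB_J(\tfrac12+it)\,S\big(V(x)x^{-it};\nu_J\big)\,dt.
\]
Apply H\"older's inequality with exponents $4$ and $2$, then \eqref{indep}, Lemma \ref{sieve} and Lemma \ref{moll}(4). The sum over $J$ factors. After multiplication by $W$, its $L^{4/3}$ norm is
\[
\ll(1+|t|)^CD_i^{1/2}\prod_{\ell<i}\|W_\ell\|_4^*\prod_{\ell\ge i}\big(e^{C\sigma_\ell(it)}+2e^{-\ell}\big).
\]
The last product is $\ll(1+|t|\log y_i)^C$. Integrating in $t$ and using \eqref{Wsize} gives the lemma.
\end{proof}

Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
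\[
\chi_i(x)=\chi\Big(\frac{\log(\sqrt X/x)}{\log Q_i}\Big),\qquad u_*(x)=\frac{\log(\sqrt X/x)}{\log\sqrt X}\chi_{i_1}(x),\qquad\Xi=\one_\cF WS(u_*).
\]

\begin{prop}\label{upper}
We have $\|\Xi\|_{4/3}\ll1$ and $\|\one_\cF WS(\chi_{i_1})\|_{4/3}\le(\log X)^{0.6+o(1)}$.
\end{prop}
\begin{proof}
Write $\chi_{i_1}=\chi_{\ell_0}+\sum_{\ell_0<i\le i_1}(\chi_i-\chi_{i-1})$. Cut the $i$-th term into functions as in Lemma \ref{window}, discarding those supported in $(0,1)$. For $i=\ell_0$ this gives $O(1)$ pieces. For $i>\ell_0$ it gives $O(D_i^3)$ pieces, on which $\log(\sqrt X/x)/\log X\ll D_i^3e^{-i^2}$. The two norms are therefore bounded by constant multiples of
\[
\sum_iD_i^7e^{-0.4i^2+O(i)}\qquad\text{and}\qquad\sum_{i\le i_1}D_i^4e^{0.6i^2+O(i)}.\qedhere
\]
\end{proof}

\begin{prop}\label{lower}
We have $\avg\Xi\gg1$.
\end{prop}
\begin{proof}
First we compare $\avg\Xi$ with $\E\Xi$. Replace the condition that $\Delta$ be squarefree by $\sum\mu(l)$, summed over $l\le X^{1/1000}$ with $l^2\mid\Delta$. The difference has $L^4$ norm $O(X^{-c})$ for both measures: use (K1) and the divisor bound for $\avg$, and Rankin's trick for $\E$. The $L^2$ norms of $S(u_*)$ are $O((\log X)^2)$. For $\avg$ this is Corollary \ref{block}. For $\E$ it holds because the $\rho(n)$ are orthogonal with norm at most $1$. By \eqref{Wsize}, the replacement changes both means by $o(1)$.

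After the replacement, $\one_\cF W$ is a combination of $O(q_0^3)$ additive characters of $(a,b)$. They have order at most $q_0=X^{1/200}$ and coefficients $O(q_0)$. By \eqref{rho}, $\rho(n)$ has Fourier coefficients of size $1/n$ at distinct points of $n^{-1}\Z^2/\Z^2$. So for each of these characters $\psi$ and each $n\le B$, Poisson summation gives
\[
\avg(\rho(n)\psi)-\E(\rho(n)\psi)\ll\one_{n\ge A/q_0}\,\frac{1+n/A}n.
\]
Summing over $n$ and $\psi$ gives $O(q_0^5X^{-1/12})$. Hence $\avg\Xi=\E\Xi+o(1)$.

Let $\one_p$ be the condition at $p$ defining $\cF$. By independence,
\[
\mathfrak m(s):=\sum_n\frac{\E(\one_\cF W\rho(n))}{n^{1/2+s}}=\prod_\ell\E\Big(W_\ell\cZ_\ell(\tfrac12+s)\prod_{p\in\cP_\ell}\one_p\Big)\prod_{p>y_{\ell_0}}\E\big(\one_pZ_p(\tfrac12+s)\big).
\]
We have $\E(\one_pZ_p(\frac12+s))=1+O(p^{-3/2})$ for $\Re s\ge-\frac14$. Expanding $W$ into characters shows that the series converges absolutely there, with absolute sum $\ll R_{\ell_0}^C$. So the terms $n>X^{1/4}$ are negligible. For the others, $\cD u_*(n)=1-(\log n+4)/\log\sqrt X$. Thus
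\[
\E\Xi=(1+o(1))\,\mathfrak m(0)+\frac{\mathfrak m'(0)}{\log\sqrt X}+o(1).
\]
Since $\prod_p\E\one_p>0$, Lemma \ref{moll}(2) gives $\mathfrak m(0)\gg1$. Lemma \ref{moll}(3) and Cauchy's estimate give $\mathfrak m'(0)\ll\log y_{\ell_0}=e^{-\ell_0^2}\log X$. Both constants are independent of $\ell_0$, so the result follows for large $\ell_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Propositions \ref{upper} and \ref{lower} and H\"older's inequality, there is $c_0>0$ such that $\Xi\ge c_0$ with probability at least $c_0$. It remains to relate $\Xi$ to the central value. Below, $\mathcal L$ denotes a quantity of size $(\log\log X)^{O(1)}$.

Let $\mathcal G\subset\cF$ consist of the pairs for which $f$ is irreducible, $X/\log\log X\le|\Delta|\le X\log\log X$, and $K$ is not exceptional in (K2). A cubic field has $O(X^{1/3+2\epsilon})$ integers of trace zero whose conjugates are $O(X^{1/6+\epsilon})$. Hence $\cF\setminus\mathcal G$ has probability $o(1)$.

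On $\mathcal G$, the function $L(s,K)$ is entire, with conductor $|\Delta|$ and root number $+1$. Let $\gamma$ be its gamma factor. Apply the functional equation with the even test function $(1-4z^2)^2e^{z^2}$. Since $\cD x^{-z}=(1-2z)^2x^{-z}$, Lemma \ref{euler} gives $L(\frac12,K)=S(F)$, where
\[
F(x)=\frac1{\pi i}\int_{(2)}\zeta_K(1+2z)H(\tfrac12+z)\frac{\gamma(\frac12+z)}{\gamma(\frac12)}\Big(\frac{\sqrt{|\Delta|}}x\Big)^z(1+2z)^2e^{z^2}\frac{dz}z.
\]
Moving the contour to the right gives $F(x)\ll\mathcal L(\sqrt X/x)^r$. Moving it to $\Re z=-1/\log\log X$ and using (K2) gives
\[
F(x)=G_0\log(\sqrt X/x)+G_1+O\big(\mathcal L(x/\sqrt X)^{1/\log\log X}\big).
\]
Here $G_0=L(1,K)H(\frac12)$ satisfies $1/\mathcal L\le G_0\le\mathcal L$, and $|G_1|\le\mathcal L$. Both estimates may be differentiated with $x\frac d{dx}$. Therefore
\[
L(\tfrac12,K)=G_0\log\sqrt X\cdot S(u_*)+G_1S(\chi_{i_1})+S(F_1),
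\]
where $F_1$ is $F(1-\chi_{i_1})$ plus $\chi_{i_1}$ times the error term.

Split $F_1$ dyadically and apply Corollary \ref{block}. The blocks below $\sqrt X/Q_{i_1}^2$ are negligible. There are $O((\log X)^{1/100})$ further blocks below $\sqrt X$, each of norm $\ll\mathcal L(\log X)^{1/100}$. The blocks above $\sqrt X$ decay rapidly. So $\|\one_{\mathcal G}S(F_1)\|_2\le(\log X)^{0.295+o(1)}$. Together with \eqref{Wsize} and Proposition \ref{upper}, this gives
\[
\big\|\one_{\mathcal G}\big(WL(\tfrac12,K)-G_0\log\sqrt X\cdot\Xi\big)\big\|_1\ll(\log X)^{0.9}.
\]

On $\mathcal G$, whenever $\Xi\ge c_0$ the subtracted term is at least $(\log X)/\mathcal L$. By Markov's inequality, $WL(\frac12,K)>0$ on a subset of $\mathcal G$ of probability at least $c_0-o(1)$. Since $W\ge0$, these pairs have $L(\frac12,K)>0$, that is, $\zeta_K(\frac12)<0$.

Finally, for a large constant $R$, the pairs outside the box $|a|\le R^2A$, $|b|\le R^3B$ have probability less than $c_0/2$. As $w$ is bounded, this box contains $\gg X^{5/6}$ of our pairs. Replacing $X$ by $X/R^6$ completes the proof. \qed

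\begin{thebibliography}{99}
\bibitem{Ahl} V. Ahlquist, \emph{Averages of Artin characters and their relation to the Davenport--Heilbronn theorem}, arXiv:2610.01837 (2026).
\bibitem{Ben} M. A. Bennett, \emph{On the representation of unity by binary cubic forms}, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, \emph{Squarefree values of polynomial discriminants I}, Invent. Math. 228 (2022).
\bibitem{FH} K. Ford and H. Halberstam, \emph{The Brun--Hooley sieve}, J. Number Theory 81 (2000).
\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.
\bibitem{Har} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.
\bibitem{Har2} A. J. Harper, \emph{Moments of random multiplicative functions, I}, Forum Math. Pi 8 (2020).
\bibitem{KM} E. Kowalski and P. Michel, \emph{Zeros of families of automorphic $L$-functions close to $1$}, Pacific J. Math. 207 (2002).
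\bibitem{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024).
\bibitem{RS} M. Radziwi\l\l{} and K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. 202 (2015).
\bibitem{SST1} A. Shankar, A. S\"odergren and N. Templier, \emph{Sato--Tate equidistribution of certain families of Artin $L$-functions}, Forum Math. Sigma 7 (2019); arXiv:1507.07031.
\bibitem{SST2} A. Shankar, A. S\"odergren and N. Templier, \emph{Central values of zeta functions of non-Galois cubic fields}, arXiv:2107.10900.
\bibitem{Sou} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. 152 (2000).
\bibitem{SY} K. Soundararajan and M. P. Young, \emph{The second moment of quadratic twists of modular $L$-functions}, J. Eur. Math. Soc. 12 (2010).
\bibitem{You} M. P. Young, \emph{Low-lying zeros of families of elliptic curves}, J. Amer. Math. Soc. 19 (2006).
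\end{thebibliography}
\end{document}
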